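# Null controllability of the heat equation on planar Lipschitz domains with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat equation on every bounded planar Lipschitz domain, with Dirichlet or Neumann conditions, is null controllable from every nonempty open set in every positive time. The result holds for $\rho\,\partial_t-\operatorname{div}(A\nabla)$ with $\rho$ and $A$ bounded, measurable and uniformly positive, provided that $\det A\in W^{s,1}$ for some $s>0$. This covers all Hölder coefficients, all coefficients of bounded variation, and all uniformly elliptic measurable Riemannian metrics. The main step is a three-disc inequality for vector-valued solutions of $|\operatorname{div}(A\nabla U)|\le\lambda|U|$ with constant $\exp(C\lambda^{1-a})$, where $a>0$.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded connected Lipschitz domain. Let $A$ be a measurable real symmetric matrix field and $\rho$ a measurable function, with
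$$\Lambda^{-1}I\le A\le\Lambda I,\qquad \Lambda^{-1}\le\rho\le\Lambda .\tag{1.1}$$
Let $\mathcal A=-\rho^{-1}\operatorname{div}(A\nabla\,\cdot)$ be the Dirichlet or Neumann operator in $L^2(\Omega,\rho\,dz)$. Write $E_\lambda$ for the span of its eigenfunctions with eigenvalue at most $\lambda$.

Given an open set $\omega\subset\Omega$, the null controllability problem asks whether every initial state of
$$\rho\,\partial_ty-\operatorname{div}(A\nabla y)=\mathbf 1_\omega h\tag{1.2}$$
can be driven to $y(T)=0$ by a control $h\in L^2((0,T)\times\omega)$.

### Previous results

For smooth data the answer is yes in every dimension, by Lebeau–Robbiano [LR] and Fursikov–Imanuvilov [FI]. For rough data, the best results I know are the following.

* **Rough domains.** Apraiz, Escauriaza, Wang and Zhang [AEWZ] treat the Dirichlet Laplacian on Lipschitz domains that are *locally star-shaped*. These include $C^1$ domains, convex domains, Lipschitz polygons and domains with Lipschitz constant below $1/2$. The same restriction appears in later work such as [GLMO].
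* **Lipschitz coefficients.** Burq and Moyano [BM] treat Lipschitz coefficients on $W^{2,\infty}$ domains, with either boundary condition. The recent work [LT] on unbounded potentials, in dimension at least three, also assumes Lipschitz $A$ and a $C^{1,1}$ boundary.
* **Jumps.** Coefficients that are regular on both sides of a regular interface are treated in [DOP, LRR, LRL].
* **Other dimensions.** In dimension one, bounded measurable coefficients suffice (Alessandrini–Escauriaza [AE]). In dimension at least three, Filonov [F] constructed compactly supported eigenfunctions with coefficients that are Hölder of every order below one. Null controllability therefore fails there for Hölder coefficients.

To my knowledge, the planar problem was open for the Laplacian on a general Lipschitz domain, and for Hölder or BV coefficients even on a disc. We settle these cases together.

### New results

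For $0<s<1$ put $[F]_{W^{s,1}(\Omega)}=\iint_{\Omega\times\Omega}|F(z)-F(z')|\,|z-z'|^{-2-s}\,dz\,dz'$.

**Theorem 1.** *Assume (1.1) and $\det A\in W^{s,1}(\Omega)$ for some $s\in(0,1)$. There is $b\in(\frac12,1)$ such that, for every nonempty open $\omega\subset\Omega$,*
$$\|u\|_{L^2(\Omega)}\le Ce^{\lambda^b}\|u\|_{L^2(\omega)}\qquad(\lambda\ge1,\ u\in E_\lambda),\tag{1.3}$$
*with $C$ independent of $\lambda$ and $u$. Consequently (1.2) is null controllable in every time $T>0$, with*
$$\|h\|_{L^2((0,T)\times\omega)}\le C\exp\big(CT^{-b/(1-b)}\big)\|y(0)\|_{L^2(\Omega)} .$$

The hypothesis holds if $A$ is Hölder of any positive order. It holds if $A\in BV$, so interfaces may have corners, cross each other or meet the boundary. It also holds for the Laplace–Beltrami operator of any uniformly elliptic measurable metric, since then $\det A=1$.

Theorem 1 follows from a local result. Write $D(z,r)$ for a disc and $\mathbb D_r=D(0,r)$.

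**Theorem 2.** *Given $\Lambda$ and $s$, there are $a\in(0,\frac18)$, $\theta\in(0,1)$ and $r_0\in(0,\frac14)$ with the following property. Let $A$ satisfy (1.1) on $\mathbb D_1$, with $[\det A]_{W^{s,1}(\mathbb D_1)}\le H$. If $\lambda\ge1$ and $U\in H^1(\mathbb D_1;\mathbb R^n)$ satisfies $|\operatorname{div}(A\nabla U)|\le\lambda|U|$, then*
$$\|U\|_{L^2(\mathbb D_{r_0})}\le e^{C\lambda^{1-a}}\,\|U\|_{L^2(\mathbb D_{r_0/2})}^{\theta}\,\|U\|_{L^2(\mathbb D_1)}^{1-\theta}.$$
*The constant $C$ depends only on $\Lambda,s,H$, and not on $n$.*

The exponent $b$ is weaker than the value $1/2$ known for regular data, but any $b<1$ suffices for control. The theorems do not cover an arbitrary measurable $\det A$, or general Lipschitz domains in higher dimensions.

### Method

One step resembles an idea of Alessandrini, Sincich and Vessella [ASV]. They recover a boundary impedance as a quotient with the solution $u$ in the denominator, in a setting where no doubling inequality is available. They show that weak lower bounds on the local $L^2$ norms of $u$, at every location and scale, still allow the division. The price is a worse modulus of continuity.

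A similar quotient appears when we pass from a system to a scalar equation. A projection $u=g\cdot U$ solves a scalar equation whose potential has $u$ in the denominator. We obtain weak lower bounds for the local norms of $u$ by choosing $g$ at random, whereas propagation along cones is used in [ASV]. Each square on which $u$ is too small is paid for by adding mass to the Laplacian of a Carleman weight. The total mass needed is $O(\lambda^{1-a})$.

Several ideas are borrowed. Quasiconformal coordinates adapted to one scalar solution go back to Bers and Nirenberg and are used in [AE]. The weighted $\bar\partial$ identity is that of Carleman and Hörmander, and the unit-mass radius is as in Christ [C]. The weight construction uses a version of Rubio de Francia's iteration and Widman's hole-filling. Lemma 4 is a minimum modulus argument of Wiman type, and (5.7) is a Teichmüller–Wittich–Belinskii estimate.

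## 2. Standard tools

In Sections 2–5, constants depend only on $\Lambda$, $s$ and parameters that are eventually fixed in terms of them. The number $\lambda$ is large, depending also on $H$. We put
$$L=(\log\lambda)^2,\qquad P=L^{10},\qquad\tau=\lambda^{3/4}.$$
For a density $V$ we write $V(E)=\int_EV$, and $\langle F\rangle_E$ denotes an average. For a disc $B$, let $CB$ be its concentric dilate, and set
$$[v]_B=\|\nabla v\|_{L^2(B)}+\langle|v|^2\rangle_B^{1/2},\qquad 
\|G\|_{*,B}=\sup\{\langle G,h\rangle:\ h\in H^1_0(B),\ \|\nabla h\|_2\le1\}.$$

**Quasiconformal maps** (see [AIM]). Let $M$ be a measurable, symmetric, uniformly elliptic matrix field on $\mathbb R^2$ with $\det M=1$. There is a quasiconformal homeomorphism $\chi$ of the plane, fixing $0$ and $1$, such that $D\chi\,M\,D\chi^T=J_\chi I$. We call it the isothermal map of $M$.

These maps, their inverses, and compositions of two of them have the following properties, with constants depending only on ellipticity:

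* They are quasisymmetric, and Hölder continuous on bounded sets.
* They change Dirichlet integrals by bounded factors.
* Their Jacobians $J$ are doubling and satisfy $\langle J^q\rangle_B^{1/q}\lesssim\langle J\rangle_B$ for some $q\in(1,2)$.

We fix this $q$ and let $q'$ be its conjugate exponent. The Hölder and Sobolev inequalities give
$$\int_BJ|v|^2\lesssim J(B)\,[v]_B^2.\tag{2.1}$$

**Elliptic estimates** (see [GT, Chapter 8] and [Me]). Suppose that $|\operatorname{div}(M\nabla U)|\lesssim V|U|$ in $2B$, where $M$ is symmetric and uniformly elliptic and $V$ is a constant multiple of such a Jacobian. If $V(B)$ is sufficiently small, then $U$ is continuous and
$$\sup_B|U|\lesssim\langle|U|^2\rangle_{2B}^{1/2},\qquad \sup_B|U|\le2\sup_{\partial B}|U|.\tag{2.2}$$
By Meyers' estimate and Hölder's inequality, there is also $\beta\in(0,\frac12)$ such that
$$\|\eta\nabla U\|_{L^2(B)}\lesssim\langle\eta\rangle_B^{\beta}\,\sup_{2B}|U|\qquad\text{whenever }0\le\eta\lesssim1.\tag{2.3}$$
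The constants do not depend on the number of components of $U$. For (2.2), use that $|U|$ is a subsolution. For (2.3), apply the scalar Meyers estimate to $g\cdot U$ and average over a standard Gaussian vector $g$.

## 3. The weight

Fix $0<\varepsilon<\varrho<1$ and consider the increasing annuli
$$\Gamma_i=\{\varepsilon/i<|w|<(i+1)\varrho\},\qquad i=1,\dots,7.$$
We construct a subharmonic weight that pays for a density $S$ everywhere, and for a larger density $W$ only where the gradient of the weight is small.

**Lemma 3.** *Let $1<p<q$ and $c_0>0$. There are $a\in(0,\frac18)$ and $C_1>0$ such that the following holds for large $\lambda$, with $N=\lambda^{1-a}$. Let $W,S\ge0$ satisfy*
$$\|W\|_{L^q(\Gamma_7)}\lesssim\lambda,\qquad\|S\|_{L^p(\Gamma_7)}\le\lambda^{1-c_0}.$$
*Then there are a density $\nu\ge0$ and a $1$-Lipschitz function $r:\mathbb R^2\to[\lambda^{-C},\sqrt{L/N}]$ such that*
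$$\mu=\frac L{r^2},\qquad\varphi(w)=-C_1N\log\frac{|w|}\varrho+\frac1{2\pi}\int_{\mathbb D_{9\varrho}}\log|w-y|\,\mu(y)\,dy\tag{3.1}$$
*satisfy:*

* **(a)** *$\nu(D(w,r(w)))\le1$ for all $w$, and $\mu(\mathbb D_{9\varrho})\lesssim N$;*
* **(b)** *$|\nabla^2\varphi|\lesssim\mu=\Delta\varphi$ on $\Gamma_6$;*
* **(c)** *$\nu\ge S+PW\mathbf 1_{\{|\nabla\varphi|\le\tau\}}$ on $\Gamma_5$;*
* **(d)** *$|\varphi|\lesssim N$ on $\Gamma_7$, and $\sup_{2\varrho\le|w|<8\varrho}\varphi\le\inf_{\varepsilon\le|w|\le\varrho}\varphi-3N$.*

*Proof.* We take $a<\min(c_0,\frac18)$ and impose one more restriction at the end. All constants below are independent of $a$.

**A fixed point.** Let $\mathcal K$ be the set of $\nu\ge0$ that vanish outside $\Gamma_7$ and satisfy $\|\nu\|_p\le N/L$. For $\nu\in\mathcal K$ define $r=r(w)$ by
$$\nu(D(w,r))+Nr^2/L=1.$$
This is the radius at which the disc has unit mass for the density $\nu+N/(\pi L)$, so $r$ is $1$-Lipschitz. Clearly $r\le\sqrt{L/N}$, and Hölder's inequality gives $r\ge\lambda^{-C}$.

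Define $\mu$ and $\varphi$ by (3.1). If $\mathcal M$ is the Hardy–Littlewood maximal operator, then
$$N\le\mu\le\pi L\,\mathcal M\nu+N.$$
Hence $\|\mu\|_{L^p(\mathbb D_{9\varrho})}\lesssim N$, which proves (a). The integral in (3.1) is $O(N)$ on $\mathbb D_{9\varrho}$, so a large fixed $C_1$ gives (d). The Calderón–Zygmund inequality gives $\|\nabla^2\varphi\|_{L^p(\Gamma_7)}\le C_2N$.

Take a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$G=PW\,\vartheta(|\nabla\varphi|/\tau)\mathbf 1_{\Gamma_5},\qquad
\mathcal T\nu=\mathbf 1_{\Gamma_7}\Big(S+\frac{G}{\max(1,\,3L\|G\|_p/N)}+\frac{|\nabla^2\varphi|}{3C_2L}\Big).$$
Each of the three terms has $L^p$ norm at most $N/(3L)$, so $\mathcal T$ maps $\mathcal K$ into itself.

For fixed $\lambda$, the function $r$ depends continuously on $\nu$ in the uniform norm, and the functions $\mu$ are uniformly bounded and uniformly Lipschitz. By interior Schauder estimates, the map $\nu\mapsto\varphi\in C^2(\overline{\Gamma_7})$ is continuous and has relatively compact range. Thus $\mathcal T$ is continuous and compact. Schauder's fixed point theorem gives $\nu=\mathcal T\nu$. We fix this $\nu$.

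**Proof of (b).** Let $w\in\Gamma_6$ and $r=r(w)$. By (a) and the last term of $\mathcal T\nu$,
$$\int_{D(w,r)}|\nabla^2\varphi|\le3C_2L.$$
On $D(w,r/2)$ we have $\Delta\varphi=\mu$ and $\mu+r|\nabla\mu|\lesssim L/r^2$. The interior estimate for Poisson's equation gives $|\nabla^2\varphi(w)|\lesssim L/r^2$.

**Proof of (c).** It suffices to show that $\|G\|_p\le N/(3L)$. Choose $\xi\in C_c^\infty(\Gamma_6)$ with $0\le\xi\le1$ and $\xi=1$ on $\Gamma_5$. Set
$$F(t)=\int_{\{|\nabla\varphi|\le t\}}\xi\mu .$$
The vector field $X=\vartheta(|\nabla\varphi|/t)\nabla\varphi$ satisfies $|X|\le2t$. By (b),
$$\operatorname{div}X\ge\mu\mathbf 1_{\{|\nabla\varphi|\le t\}}-C\mu\mathbf 1_{\{t<|\nabla\varphi|\le2t\}}.$$
Integrating against $\xi$ gives $F(t)\le C(F(2t)-F(t))+Ct$. Therefore
$$F(t)\le2^{-c}F(2t)+t$$
for a constant $c\in(0,1)$. Iterate from $t=2\tau$ to $t\approx N$, and use $F\lesssim N$. This gives $F(2\tau)\lesssim N(\tau/N)^c$. Since $\mu\ge N$,
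$$|\{w\in\Gamma_5:|\nabla\varphi|\le2\tau\}|\lesssim(\tau/N)^c\le\lambda^{-c/8}.$$
By Hölder's inequality, $\|G\|_p\lesssim P\lambda^{1-\frac c8(\frac1p-\frac1q)}$. Choosing $a<\frac c8(\frac1p-\frac1q)$ finishes the proof. ∎

Define the local frequency
$$f=|\nabla\varphi|+L/r.$$
Splitting the integral for $\nabla\varphi(w)$ at distance $r(w)/2$, and using (a) and (b), we get
$$f\lesssim N/r,\qquad|\nabla\log f|\lesssim1/r\le f/L\qquad\text{on }\Gamma_6.\tag{3.2}$$

Points where $r$ is extremely small lie in deep wells of $\varphi$.

**Lemma 4.** *There is $\ell_0$, depending only on $q$, with the following property for large $\lambda$. If $w_0\in\overline{\Gamma_4}$ and $r(w_0)\le\lambda^{-\ell_0}$, then for some $t\in[r(w_0),\lambda^{-q'}]$,*
$$\varphi\ge\varphi(w_0)+cL\quad\text{on }\partial D(w_0,t).$$

*Proof.* Let $\mathfrak n(t)=\mu(D(w_0,t)\cap\mathbb D_{9\varrho})$. Then $\mathfrak n(r(w_0))\gtrsim L$ and $\mathfrak n\le\lambda$. Let $M$ be a large absolute constant, and choose $\epsilon_0\in(0,\frac12)$ with $M^{\epsilon_0}\le2$. Put $\ell_0=q'+1+1/\epsilon_0$.

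Let $t_0$ maximize $\mathfrak n(t)t^{-\epsilon_0}$ over $t\ge r(w_0)$. Then
$$t_0\le\lambda^{1/\epsilon_0}r(w_0)\le\lambda^{-q'-1},\qquad \mathfrak n(t)\le\mathfrak n(t_0)(t/t_0)^{\epsilon_0}\quad(t\ge t_0).$$
Put $T=Mt_0$. If $|w-w_0|=t\in[T,2T]$, then (3.1) gives
$$2\pi(\varphi(w)-\varphi(w_0))\ge\int_0^\infty\log|1-t/x|\,d\mathfrak n(x)-1.$$
The average of $\log|1-t/x|$ over $t\in[T,2T]$ is at least $\log(M-1)$ when $x\le t_0$. For every $x>0$ it is at least $-C\min(1,T/x)$, with $C$ absolute. Moreover,
$$\int_0^\infty\min(1,T/x)\,d\mathfrak n(x)=T\int_T^\infty\frac{\mathfrak n(x)}{x^2}\,dx\le4\mathfrak n(t_0).$$
Fix $M$ with $\log(M-1)\ge4C+1$. Then for some $t\in[T,2T]$ we have $2\pi(\varphi-\varphi(w_0))\ge\mathfrak n(t_0)-1\gtrsim L$ on the whole circle. ∎

## 4. A Carleman estimate

By the Vitali covering lemma, choose finitely many points $w_j\in\overline{\Gamma_4}$ and **cells**
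$$B_j=D(w_j,1/f(w_j))$$
such that the discs $\frac12B_j$ cover $\Gamma_4$ and the discs $\frac1{10}B_j$ are disjoint. We write $f_j,r_j,\varphi_j,k_j$ for values at $w_j$, and put $D_j=D(w_j,r_j/4)\subset\Gamma_5$.

By (3.2), $f\approx f_j$ and $r\approx r_j$ on $D_j$. For any fixed $C$ and large $\lambda$, the discs $CB_j$ lie in $\frac12D_j$ and have bounded overlap, and $\varphi=\varphi_j+O(1)$ on $CB_j$. The number of cells and all the $f_j$ are bounded by a fixed power of $\lambda$.

Choose nonnegative $\theta_j\in C_c^\infty(B_j)$ with $\sum\theta_j=1$ on $\Gamma_4$ and $|\nabla^i\theta_j|\lesssim f_j^i$ for $i\le2$.

**Lemma 5.** *Let $k=1$, or let $k$ be a positive constant multiple of $f^{-2}$. Fix $C_*\ge1$. Every $v\in H^1(\mathbb R^2;\mathbb R^n)$ supported in $\Gamma_3$ satisfies*
$$\sum_j\nu(C_*B_j)\,k_j^2\,[v]_{C_*B_j}^2\,e^{2\varphi_j}\lesssim L^4\sum_jk_j^2\,\|\Delta v\|_{*,B_j}^2\,e^{2\varphi_j}.\tag{4.1}$$

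*Proof.* By summing over components, we may assume that $v$ is scalar. In Steps 1 and 2 we take $v\in H^2$ with compact support in $\Gamma_4$, and set
$$X=kf^{-1}e^\varphi|\nabla v|,\qquad Z=ke^\varphi|v|,\qquad\mathcal J=\int k^2f^{-2}e^{2\varphi}|\Delta v|^2 .$$

**Step 1: integral estimates.** Let $T=\bar\partial-(\bar\partial\varphi)$, so that $T^*=-\partial-(\partial\varphi)$. For $h\in H^1$ with compact support in $\Gamma_4$,
$$\|Th\|_2^2=\|T^*h\|_2^2+\tfrac12\int\mu|h|^2,\qquad\bar\partial|h|^2=\bar h\,Th-h\,\overline{T^*h}.$$
Hence $\int(|\nabla|h||^2+\mu|h|^2)\lesssim\|Th\|_2^2$. For $h=kf^{-1}e^\varphi\partial v$ we have
$$Th=\tfrac14kf^{-1}e^\varphi\Delta v+h\,\bar\partial\log(k/f).$$
The last term can be absorbed, because $|\nabla\log(k/f)|^2\lesssim r^{-2}=\mu/L$. Thus
$$\int(|\nabla X|^2+\mu X^2)\lesssim\mathcal J.\tag{4.2}$$

For real $h$ we have $\int|\nabla h-h\nabla\varphi|^2=\int\big(|\nabla h|^2+(|\nabla\varphi|^2+\mu)h^2\big)$. Also $|\nabla\varphi|^2+\mu\ge f^2/(2L)$. Taking $h=\xi ve^\varphi$ with $\xi$ Lipschitz gives
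$$\int f^2\xi^2v^2e^{2\varphi}\lesssim L\int\big(\xi^2|\nabla v|^2+|\nabla\xi|^2v^2\big)e^{2\varphi}.\tag{4.3}$$
For $\xi=k/(fr)$ we have $|\nabla\xi|\lesssim f\xi/L$, so the last term is absorbed. This gives $\int r^{-2}Z^2\lesssim\int\mu X^2$. Together with (4.2),
$$\int\mathcal E\lesssim\mathcal J,\qquad\text{where }\ \mathcal E=|\nabla X|^2+r^{-2}(X^2+Z^2).\tag{4.4}$$

**Step 2: one cell.** Let $E_j=\int_{D_j}\mathcal E$. For $t\ge1/f_j$,
$$\int_{D(w_j,t)\cap D_j}X^2\lesssim t^2\log(2+r_jf_j)\,E_j\lesssim t^2LE_j.\tag{4.5}$$
To see this, apply Poincaré's inequality on the concentric dyadic discs with radii between $t$ and $r_j/4$, and sum the differences of their averages by Cauchy–Schwarz.

Let $\zeta_j$ be a cutoff for $D_j$, equal to $1$ on $\frac12D_j$, with $|\nabla\zeta_j|\lesssim1/r_j$. Use (4.3) with
$$\xi=\zeta_j\,(1+f_j|w-w_j|/L)^{-2}.$$
Here $|\nabla\xi|\lesssim f_j\xi/L+r_j^{-1}\mathbf 1_{D_j}$. After absorption and multiplication by $k_j^2$, we obtain
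$$f_j^2\int\xi^2Z^2\lesssim Lf_j^2\int\xi^2X^2+LE_j\lesssim L^4E_j.$$
The last inequality follows by summing (4.5) over the radii $t=2^iL/f_j$, $i\ge0$, with weights $2^{-4i}$. Since $\xi\gtrsim1$ on $C_*B_j$, another use of (4.5) gives
$$k_j^2[v]_{C_*B_j}^2e^{2\varphi_j}\lesssim f_j^2\int_{C_*B_j}(X^2+Z^2)\lesssim L^4E_j.$$

If $w\in D_j$, then $C_*B_j\subset D_j\subset D(w,r(w))$. Bounded overlap and Lemma 3(a) therefore give $\sum_j\nu(C_*B_j)\mathbf 1_{D_j}\lesssim1$. By (4.4), the left side of (4.1) is $\lesssim L^4\mathcal J$.

**Step 3: sources in $H^{-1}$.** Now let $v$ be as in the statement. Solve $\Delta v_j=\Delta v$ in $B_j$ with $v_j\in H_0^1(B_j)$, so that $\|\nabla v_j\|_2=\|\Delta v\|_{*,B_j}$. Put $v'=\sum\theta_jv_j$. Then
$$\Delta(v-v')=-\sum_j(2\nabla\theta_j\cdot\nabla v_j+v_j\Delta\theta_j).$$
The $j$-th term has $L^2$ norm $\lesssim f_j\|\Delta v\|_{*,B_j}$. Thus Steps 1 and 2 apply to $v-v'$, and its $\mathcal J$ is bounded by a constant times the sum on the right of (4.1). The contribution of $v'$ to the left side obeys the same bound, because $\nu(C_*B_j)\le1$. ∎

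## 5. Proof of Theorem 2

### 5.1. Isothermal coordinates

Let $\sigma=\sqrt{\det A}$, and let $\sigma_0$ be its mollification at scale $\lambda^{-1/4}$. On $\mathbb D_{1/2}$ we have $\sigma_0\approx1$ and $|\nabla\sigma_0|\lesssim\lambda^{1/4}$. Also $\|\sigma-\sigma_0\|_{L^1(\mathbb D_{1/2})}\lesssim H\lambda^{-s/4}$.

Let $x=\chi(z)$ be the isothermal map of $A/\sigma$, extended by $I$ outside $\mathbb D_1$. Put
$$O=\chi(\mathbb D_{1/2}),\qquad\kappa=(\sigma/\sigma_0)\circ\chi^{-1},\qquad\eta=|\kappa-1|\mathbf 1_O,\qquad V=\lambda J_{\chi^{-1}}.$$
We keep the name $U$ in all coordinate systems. Computing $\operatorname{div}(\sigma_0^{-1}A\nabla U)$ and changing variables gives, in $O$,
$$\operatorname{div}(\kappa\nabla U)=R+\mathbf d\cdot\nabla U,\qquad|R|\lesssim V|U|,\qquad|\mathbf d|^2\lesssim\lambda^{-1/2}V.\tag{5.1}$$
The vector field $\mathbf d$ is the same for all components. The reverse Hölder inequality gives, for large $\lambda$,
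$$\|V\|_{L^q(O)}\lesssim\lambda,\qquad\int\eta\le\lambda^{-\alpha},\qquad\alpha=\frac s{5q'}.$$
The original inequality becomes $|\operatorname{div}((\sigma\circ\chi^{-1})\nabla U)|\le V|U|$. So (2.2) and (2.3) apply in these coordinates.

### 5.2. Choosing a scalar projection

Put $K=\lambda^{\alpha\beta}$. For a dyadic square $Q\subset O$ with center $x_Q$ and side $t=t_Q\le1$, define
$$\delta_Q=V(Q),\qquad I_Q=\int\frac{\eta(y)\,dy}{(t+|y-x_Q|)^2},\qquad\eta_Q=\min(1,I_Q)^\beta,$$
$$k_Q=K\lambda t^2,\qquad e_Q=\delta_Q+k_Q\eta_Q.$$
Each of these quantities changes by a bounded factor between squares of comparable side $t$ at distance $\lesssim t$.

For $g\in\mathbb R^n$ set
$$\gamma_Q=\frac{\|g\cdot U\|_{L^2(Q)}}{\|U\|_{L^2(Q)}},\qquad m_Q=\Big(\frac{e_Q}{\gamma_Q+e_Q+k_Q}\Big)^2,$$
with $\gamma_Q=1$ if $U=0$ on $Q$.

We shall apply Lemma 5 to $g\cdot U$ and to a copy of $U$ of local amplitude $k_Q$. The number $e_Q$ measures the error in their equations, and $m_Q$ is the mass needed to absorb it.

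Let $\mathcal Q$ be the family of these squares with $t_Q\ge\lambda^{-\ell_1}$. The constant $\ell_1$ depends only on $\Lambda$ and is specified in §5.4.

**Lemma 6.** *There are $c_1=c_1(\Lambda,s)>0$ and $g\in\mathbb R^n$ such that*
$$\sum_{Q\in\mathcal Q}m_Q\le\lambda^{1-c_1},\tag{5.2}$$
*and such that every dyadic $Q\subset O$ with $t_Q\le1$ satisfies*
$$\|g\cdot F\|_{L^{d}(Q)}\le\log(\lambda/t_Q)\,\|F\|_{L^{d}(Q)}\tag{5.3}$$
*for $(F,d)=(R,q),\ (U,2),\ (\partial_1U,2),\ (\partial_2U,2)$.*

*Proof.* Let $g$ be a standard Gaussian vector. After a rotation, $\gamma_Q^2=\sum\pi_ig_i^2$ with $\pi_i\ge0$ and $\sum\pi_i=1$. For $y>0$,
$$\mathbb P(\gamma_Q\le y)\le e\,\mathbb E\,e^{-\gamma_Q^2/y^2}=e\prod_i(1+2\pi_i/y^2)^{-1/2}\le e(1+2/y^2)^{-1/2}\le2y.$$
The final bound also holds when $U=0$ on $Q$. Integrating it gives $\mathbb E(\gamma_Q+y)^{-2}\le2/y$. Hence
$$\mathbb E\,m_Q\lesssim\frac{e_Q^2}{e_Q+k_Q}\lesssim\frac{\delta_Q^2}{\delta_Q+k_Q}+k_Q\eta_Q^2.$$

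Sum over the squares of $\mathcal Q$ with a fixed side $t$. Since $1<q<2$,
$$\sum\frac{\delta_Q^2}{\delta_Q+k_Q}\le\sum\delta_Q^qk_Q^{1-q}\le(K\lambda)^{1-q}\int_OV^q\lesssim\lambda K^{1-q}.$$
Next, $\sum t^2I_Q\lesssim\log\lambda\int\eta\le\lambda^{-\alpha}\log\lambda$. By concavity,
$$\sum k_Q\eta_Q^2\lesssim K\lambda\,(\lambda^{-\alpha}\log\lambda)^{2\beta}\le\lambda^{1-\alpha\beta}\log\lambda.$$
There are $O(\log\lambda)$ side lengths. By Markov's inequality, (5.2) holds with $c_1=\alpha\beta(q-1)/2$, with probability tending to one.

For (5.3), put $i=\log(\lambda/t_Q)$. Minkowski's inequality gives
$$\big(\mathbb E\|g\cdot F\|_{L^d(Q)}^i\big)^{1/i}\le C\sqrt i\,\|F\|_{L^d(Q)}.$$
So (5.3) fails with probability at most $(C/\sqrt i)^i\le(t_Q/\lambda)^3$. The sum of these probabilities over all squares is $O(\lambda^{-3})$. ∎

Fix such a $g$ and put $u=g\cdot U$.

### 5.3. Coordinates adapted to $u$, and the weight

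At points of $O$ where $\nabla u\ne0$, let $M$ have eigenvalue $\kappa$ in the direction of $\nabla u$ and eigenvalue $1/\kappa$ in the orthogonal direction. Put $M=I$ elsewhere. Then
$$\det M=1,\qquad M\nabla u=\kappa\nabla u,\qquad|M-I|+|M-\kappa I|\lesssim\eta\quad\text{in }O.$$
Let $w=\psi(x)$ be the isothermal map of $M$. Let $W=\lambda J_{(\psi\circ\chi)^{-1}}$ and $\tilde R$ be the push-forwards of the densities $V$ and $R$. In $\psi(O)$, equation (5.1) gives
$$\Delta u=g\cdot\tilde R+\tilde{\mathbf d}\cdot\nabla u,\qquad\Delta U=\tilde R+\tilde{\mathbf d}\cdot\nabla U+\operatorname{div}Y,\tag{5.4}$$
where, for every measurable $E\subset\psi(O)$,
$$|\tilde R|\lesssim W|U|,\qquad|\tilde{\mathbf d}|^2\lesssim\lambda^{-1/2}W,\qquad\|Y\|_{L^2(E)}\lesssim\|\eta\nabla_xU\|_{L^2(\psi^{-1}E)}.$$
The purpose of this change of variables is that the equation for $u$ has no divergence term.

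Choose $\varrho$, $r_0$ and $\varepsilon$, in this order and depending only on $\Lambda$, so that
$$\mathbb D_{10\varrho}\subset\psi\chi(\mathbb D_{1/4}),\qquad\psi\chi(\mathbb D_{r_0})\subset\mathbb D_\varrho,\qquad\mathbb D_{2\varepsilon}\subset\psi\chi(\mathbb D_{r_0/4}).\tag{5.5}$$
On $\Gamma_7$ define
$$S=P\Big(\sum_{Q\in\mathcal Q}m_Q\frac{\mathbf 1_{\psi(Q)}}{|\psi(Q)|}+\lambda^{-1/2}W+W\mathbf 1_{\{W>\lambda^{9/8}\}}+\lambda^{3/4}\Big).$$
The sum over $\mathcal Q$ has integral at most $\lambda^{1-c_1}$. It is bounded by $\lambda^{C(\Lambda)}$, because $\psi^{-1}$ is Hölder continuous. So its $L^p$ norm is at most $\lambda^{1-c_1/2}$ if $p\in(1,q)$ is close enough to $1$. Also $\|W\|_{L^q(\Gamma_7)}\lesssim\lambda$, and hence
$$\int_{\Gamma_7\cap\{W>\lambda^{9/8}\}}W^p\lesssim\lambda^{p-(q-p)/8}.$$
Thus $\|S\|_{L^p(\Gamma_7)}\le\lambda^{1-c_0}$, with $p$ and $c_0>0$ depending only on $\Lambda$ and $s$. Apply Lemma 3, which fixes $a$ and $N$, and take the cells of Section 4.

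We claim that every cell satisfies
$$W(B_j)^2+\lambda^{-1/2}W(B_j)\lesssim P^{-1}\nu(B_j)\le P^{-1}.\tag{5.6}$$
The second term is controlled because $\nu\ge S$. For the first term there are two cases.

* If $f_j\le\tau/2$, then $|\nabla\varphi|\le\tau$ on $B_j$. Lemma 3(c) gives $W(B_j)\le\nu(B_j)/P\le1$.
* If $f_j>\tau/2$, then $W(B_j)\le\lambda^{9/8}|B_j|+\nu(B_j)/P$, and $(\lambda^{9/8}|B_j|)^2\lesssim\lambda^{3/4}|B_j|\le\nu(B_j)/P$.

This proves (5.6). In particular, (2.2) and (2.3) are available at the scale of every cell.

Suppose now that $\Delta v=G+G'$, with $|G'|\lesssim W|v|+\lambda^{-1/4}W^{1/2}|\nabla v|$. By (2.1) and (5.6),
$$\|G'\|_{*,B_j}^2\lesssim P^{-1}\nu(B_j)[v]_{B_j}^2.$$
Since $L^4/P\to0$, this term is absorbed by the left side of (4.1). **Thus (4.1) holds with $G$ in place of $\Delta v$.**

### 5.4. Cells and squares

Let $Q_j$ be a dyadic square containing $x_j=\psi^{-1}(w_j)$ whose side $t_j$ satisfies
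$$\tfrac12\operatorname{diam}\psi^{-1}(B_j)<t_j\le\operatorname{diam}\psi^{-1}(B_j).$$
Write $e_j=e_{Q_j}$ and $I_j=I_{Q_j}$.

By quasisymmetry, the preimage of a fixed dilate of $B_j$ lies in a fixed dilate of $Q_j$, and the image of a fixed dilate of $Q_j$ lies in a fixed dilate of $B_j$. In particular $\delta_{Q_j}\approx W(B_j)$. Hölder continuity of the maps and their inverses gives
$$\lambda^{-C}\le t_j\le\lambda^{-c},\qquad e_j\ge\delta_{Q_j}\ge\lambda^{-C}.$$
For large $\lambda$, fixed dilates of $Q_j$ lie in $O$.

If $r_j>\lambda^{-\ell_0}$, then $f_j\le\lambda^{\ell_0+1}$ by (3.2). Hence $t_j\ge\lambda^{-\ell_1}$, where $\ell_1$ depends only on $\ell_0$ and on the Hölder exponent of $\psi$. This is our choice of $\ell_1$. It depends only on $\Lambda$, and not on $g$, $p$ or $a$.

Next we show that
$$|\log(t_jf_j)|\lesssim1+I_j.\tag{5.7}$$
Let $\mathfrak m$ be the conformal modulus of the image under $\psi$ of the ring $\{t_j<|x-x_j|<1\}$. We normalize the modulus of a round ring to be the logarithm of the ratio of its radii. Quasisymmetry gives $\mathfrak m=\log f_j+O(1)$.

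The Dirichlet integral in $w$ equals $\int M\nabla v\cdot\nabla v\,dx$. Put $h=\log(1/t_j)$. Since $|M-I|\lesssim\eta$, both $d\log|x-x_j|$ and $d\arg(x-x_j)$ have energy at most $2\pi(h+CI_j)$ on the ring. On a ring of modulus $\mathfrak m$, a function whose two constant boundary values differ by $h$ has energy at least $2\pi h^2/\mathfrak m$. A closed form of period $2\pi$ has energy at least $2\pi\mathfrak m$. Therefore
$$h-CI_j\le\frac{h^2}{h+CI_j}\le\mathfrak m\le h+CI_j,$$
which proves (5.7).

Define
$$k=K\lambda f^{-2},\qquad\Theta=\sum_{j:\ I_j\le1}\theta_j.$$
Nearby cells have comparable $I_j$. So for each fixed $C$, and each cell with $CB_j\subset\Gamma_4$:

* **(i)** If $\Theta\not\equiv0$ on $CB_j$, then $I_j\lesssim1$. By (5.7), $k_j\approx k_{Q_j}$.
* **(ii)** If $\Theta\not\equiv1$ on $CB_j$, then $I_j\gtrsim1$. Hence $k_{Q_j}\lesssim e_j$.

### 5.5. The errors

Take $\zeta\in C_c^\infty(\Gamma_3)$ equal to $1$ on $\Gamma_2$. Put
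$$\Xi=\zeta\Theta,\qquad v^{(1)}=\zeta u,\qquad v^{(2)}=\Xi U.$$
By (5.4),
$$\Delta v^{(1)}=G_1+\tilde{\mathbf d}\cdot\nabla v^{(1)},\qquad \Delta v^{(2)}=G_2+\Xi\tilde R+\tilde{\mathbf d}\cdot\nabla v^{(2)},$$
where
$$G_1=\zeta\,g\cdot\tilde R+2\nabla\zeta\cdot\nabla u+u\,(\Delta\zeta-\tilde{\mathbf d}\cdot\nabla\zeta),$$
$$G_2=\Xi\operatorname{div}Y+2\nabla\Xi\cdot\nabla U+U\,(\Delta\Xi-\tilde{\mathbf d}\cdot\nabla\Xi).$$
The terms other than $G_1$ and $G_2$ are of the type absorbed in §5.3.

Let $U_j=\sup_{C_3B_j}|U|$, with $C_3$ a sufficiently large constant. Cover $\psi^{-1}(B_j)$ by a disc $B'$ of radius $\approx t_j$, and cover $B'$ by boundedly many dyadic squares of side $t_j$. From (2.1), (2.3), (5.3) and $\langle\eta\rangle_{B'}\lesssim\min(1,I_j)$, we get
$$[U]_{B_j}\lesssim U_j,\qquad[u]_{B_j}\lesssim\sqrt L\,U_j,\qquad\|Y\|_{L^2(B_j)}\lesssim\eta_{Q_j}U_j.$$
For $h\in H^1_0(B_j)$, Sobolev's inequality gives $\|h\circ\psi\|_{L^{q'}(B')}\lesssim t_j^{2/q'}\|\nabla h\|_2$. Using (5.3) and the reverse Hölder inequality,
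$$\|g\cdot\tilde R\|_{*,B_j}\lesssim\sqrt L\;t_j^{2/q'}\|V\|_{L^q(CB')}\,U_j\lesssim\sqrt L\,\delta_{Q_j}U_j.$$

Suppose that $B_j\subset\Gamma_2$. There are three cases for $G_2$.

* If $\Theta\equiv0$ on $B_j$, then $G_2=0$ there.
* If $\Theta\equiv1$ on $B_j$, then $G_2=\operatorname{div}Y$ there. By (i), $k_j\|G_2\|_{*,B_j}\lesssim k_{Q_j}\eta_{Q_j}U_j\le e_jU_j$.
* Otherwise, $|\nabla^i\Xi|\lesssim f_j^i$ and (5.6) give $\|G_2\|_{*,B_j}\lesssim U_j$. By (i) and (ii), $k_j\lesssim e_j$.

On the remaining cells, the same local estimates give bounds polynomial in $\lambda$. Altogether,
$$\|G_1\|_{*,B_j}^2+k_j^2\|G_2\|_{*,B_j}^2\lesssim
\begin{cases}L\,e_j^2U_j^2&\text{if }B_j\subset\Gamma_2,\\ \lambda^CU_j^2&\text{for every }j.\end{cases}\tag{5.8}$$

### 5.6. Absorbing the errors

By (2.2), there is a dyadic square $Q$ of side $t_j$, at distance $\lesssim t_j$ from $Q_j$, such that
$$U_j^2\lesssim\langle|U|^2\rangle_Q .$$
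Fix $C_*\ge C_3$ so that $\psi(Q)\subset C_*B_j$ for all such squares. Call $j$ **regular** if $r_j>\lambda^{-\ell_0}$ and $C_*B_j\subset\Gamma_2$. We claim that every regular $j$ satisfies
$$e_j^2U_j^2\lesssim P^{-1}\nu(C_*B_j)\Big([v^{(1)}]_{C_*B_j}^2+k_j^2[v^{(2)}]_{C_*B_j}^2\Big).\tag{5.9}$$

For regular $j$ the square $Q$ belongs to $\mathcal Q$. Since $\nu\ge S$,
$$Pm_Q\le\nu(C_*B_j)\le1.$$
By the definition of $m_Q$, this implies $e_Q\le2P^{-1/2}(\gamma_Q+k_Q)$. Consequently,
$$e_j^2U_j^2\lesssim e_Q^2\langle|U|^2\rangle_Q\lesssim m_Q(\gamma_Q^2+k_Q^2)\langle|U|^2\rangle_Q .$$
By (2.1), applied to the Jacobian of $\psi^{-1}$,
$$\gamma_Q^2\langle|U|^2\rangle_Q=\langle u^2\rangle_Q\lesssim[v^{(1)}]_{C_*B_j}^2 .$$
If $\Theta\equiv1$ on $C_*B_j$, then (i) and (2.1) give $k_Q^2\langle|U|^2\rangle_Q\lesssim k_j^2[v^{(2)}]_{C_*B_j}^2$. Otherwise (ii) gives $k_Q\lesssim e_Q\le2P^{-1/2}(\gamma_Q+k_Q)$, so that $k_Q\le\gamma_Q$ for large $\lambda$. This proves (5.9) in both cases.

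Multiply (5.9) by $e^{2\varphi_j}$ and sum over regular $j$. Apply (4.1) to $v^{(1)}$ with weight $1$, and to $v^{(2)}$ with weight $k$. By (5.8),
$$\sum_{j\text{ regular}}e_j^2U_j^2e^{2\varphi_j}\lesssim\frac{L^5}P\sum_{j\text{ regular}}e_j^2U_j^2e^{2\varphi_j}+\lambda^C\sum_{j\text{ not regular}}U_j^2e^{2\varphi_j}.$$
The first term on the right is absorbed. Since $e_j\ge\lambda^{-C}$ and there are at most $\lambda^C$ cells,
$$\max_jU_je^{\varphi_j}\le\lambda^C\max_{j\text{ not regular}}U_je^{\varphi_j}.\tag{5.10}$$

### 5.7. Conclusion

Put
$$\mathfrak M=\sup_{\Gamma_5}|U|e^\varphi,\qquad\mathfrak B=\sup_{\Gamma_5\setminus\Gamma_1}|U|e^\varphi.$$
Let $j$ be an index that is not regular. If $C_*B_j\not\subset\Gamma_2$, then $C_*B_j\subset\Gamma_5\setminus\Gamma_1$, and so $U_je^{\varphi_j}\lesssim\mathfrak B$.

Otherwise $r_j\le\lambda^{-\ell_0}$. Take the disc $D(w_j,t)$ given by Lemma 4. It contains $C_3B_j$, and its $W$-mass is $\lesssim\lambda t^{2/q'}\le\lambda^{-1}$. In the $w$ coordinates, the original inequality has the form required in Section 2, with $W$ in place of $V$. The maximum principle in (2.2) therefore gives
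$$U_je^{\varphi_j}\le2e^{\varphi_j}\sup_{\partial D(w_j,t)}|U|\le2e^{-cL}\mathfrak M.$$

The cells cover $\Gamma_1$, so (5.10) yields $\mathfrak M\le\lambda^C(\mathfrak B+e^{-cL}\mathfrak M)$. Since $L=(\log\lambda)^2$, it follows that $\mathfrak M\le2\lambda^C\mathfrak B$ for large $\lambda$. By Lemma 3(d),
$$\sup_{|w|\le\varrho}|U|\le e^{CN}\sup_{|w|\le\varepsilon}|U|+e^{-2N}\sup_{|w|\le6\varrho}|U|.$$
Return to the $z$ coordinates using (5.5). Apply (2.2) there on discs of radius $c\lambda^{-1/2}$. This gives
$$\|U\|_{L^2(\mathbb D_{r_0})}\le e^{C_4N}\|U\|_{L^2(\mathbb D_{r_0/2})}+e^{-N}\|U\|_{L^2(\mathbb D_1)}\tag{5.11}$$
for $\lambda\ge\lambda_0(\Lambda,s,H)$, with $C_4=C_4(\Lambda,s)$.

The hypothesis on $U$ remains true when $\lambda$ is increased. Hence (5.11) holds for every $N\ge N_0=\max(\lambda,\lambda_0)^{1-a}$. If $U=0$ on $\mathbb D_{r_0/2}$, let $N\to\infty$. Otherwise take
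$$\theta=\frac1{C_4+1},\qquad N=N_0+\theta\log\frac{\|U\|_{L^2(\mathbb D_1)}}{\|U\|_{L^2(\mathbb D_{r_0/2})}}.$$
Theorem 2 follows. ∎

## 6. Proof of Theorem 1

In this section norms are taken in $L^2(\rho\,dz)$, and constants may depend on $\Omega,\omega,A,\rho$. It suffices to prove (1.3) for large $\lambda$ and real $u\in E_\lambda$ with $\|u\|_\Omega=1$. Fix a disc $\omega'\Subset\omega$.

**Step 1: a system.** Define
$$U=\big((2\lambda)^{-i}\mathcal A^iu\big)_{i\ge0}.$$
Since $u$ is a finite sum of eigenfunctions, $U$ takes values in a finite-dimensional subspace of $\ell^2$. Its $i$-th component has norm at most $2^{-i}$, so $1\le\|U\|_\Omega\le2$. The operator $\mathcal A/(2\lambda)$ shifts the components. Therefore
$$|\operatorname{div}(A\nabla U)|\le2\Lambda\lambda|U|\quad\text{in }\Omega.$$

**Step 2: propagation up to the boundary.** Near a boundary point, after a rotation, $\Omega$ is the region above a Lipschitz graph $z_2=\phi(z_1)$. Flatten it by $(z_1,z_2)\mapsto(z_1,z_2-\phi(z_1))$. This map is bi-Lipschitz with Jacobian one, and the transformed coefficient matrix $A'$ has the same determinant as $A$ at corresponding points.

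Extend $A'$ across the axis by $A'(z_1,-z_2)=JA'(z_1,z_2)J$, where $J=\operatorname{diag}(1,-1)$. Extend $U$ oddly in the Dirichlet case and evenly in the Neumann case. The differential inequality then holds weakly in a full rectangle. The determinant still belongs to $W^{s,1}$, since this space is preserved by bi-Lipschitz maps and by even reflection.

Thus Theorem 2, rescaled, applies on small discs in $\Omega$ and in each of finitely many such rectangles. We may use a common value of $a$, independent of $\omega$. Each application passes from a disc to its double. Finitely many chains of discs starting in $\omega'$ cover a compact interior region, and then a neighborhood of $\partial\Omega$. Since $\|U\|_\Omega\le2$, we obtain $\|U\|_\Omega\le e^{C\lambda^{1-a}}\|U\|_{\omega'}^{\theta'}$ for some $\theta'>0$. Hence
$$\|U\|_{\omega'}\ge e^{-C\lambda^{1-a}}.\tag{6.1}$$

**Step 3: from $U$ back to $u$.** Fix $b\in(1-a,1)$, and suppose that $\|u\|_\omega\le e^{-\lambda^b}$. The Davies–Gaffney estimate [D], which requires only (1.1), states that
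$$\|\mathbf 1_{\omega'}e^{-t\mathcal A}\mathbf 1_{\Omega\setminus\omega}\|\le e^{-c/t}\qquad(t>0).$$
Put $t_0=c\lambda^{-b}$. The entire function $F(t)=(e^{-t\mathcal A}u)|_{\omega'}$ satisfies
$$\|F(t)\|\le2e^{-\lambda^b}\quad(0\le t\le t_0),\qquad\|F(t)\|\le e^{c\lambda^{1-b}}\quad(t\in\mathbb C,\ |t|\le t_0).$$
Apply the two-constants theorem in the disc $|t|<t_0$ slit along $[0,t_0]$. Since $b>1/2$, for large $\lambda$ it gives $\|F(t)\|\le e^{-c'\lambda^b}$ on $|t|\le t_0/2$. By Cauchy's estimates, for $i\le\lambda$,
$$(2\lambda)^{-i}\|\mathcal A^iu\|_{\omega'}\le i!\,(\lambda t_0)^{-i}e^{-c'\lambda^b}\le\lambda^ie^{-c'\lambda^b}.$$
Use this bound for $i\le c'\lambda^b/(2\log\lambda)$, and the bound $2^{-i}$ for the other components. We obtain
$$\|U\|_{\omega'}\le\exp(-c''\lambda^b/\log\lambda).$$
Since $b>1-a$, this contradicts (6.1) for large $\lambda$. This proves (1.3).

**Step 4: control.** We use the Lebeau–Robbiano theorem in its abstract form [Mi]. Let $\mathcal A\ge0$ be self-adjoint and let $B$ be bounded. Suppose that $\|u\|\le Ce^{C\lambda^b}\|B^*u\|$ on the spectral subspace of $[0,\lambda]$ for all $\lambda\ge1$, where $0<b<1$. Then $y'+\mathcal Ay=Bh$ is null controllable in every time $T>0$, with cost at most $C\exp(CT^{-b/(1-b)})$.

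Apply this with $B=\mathbf 1_\omega$, and multiply the resulting control by $\rho$. This gives the assertion for (1.2). ∎
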